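\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ku}{\mathcal{K}u}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\sS}{\mathsf S}
\newcommand{\sK}{\mathsf K}
\newcommand{\sG}{\mathsf G}
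\newcommand{\fj}{\mathfrak j}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\bc}{\mathbf c}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Quartic double solids and Gushel--Mukai threefolds]{A strong Torelli theorem for quartic double solids and Gushel--Mukai threefolds, and Kuznetsov's conjecture over any field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all isomorphisms between the polarized intermediate Jacobians of smooth complex quartic double solids and Gushel--Mukai threefolds. For two quartic double solids they are exactly the isomorphisms of the threefolds. For two Gushel--Mukai threefolds they are, up to sign, the isomorphisms and dualities of the associated Lagrangians. Between the two families there are none. We also prove that the Kuznetsov components of a quartic double solid and of a Gushel--Mukai threefold are inequivalent over every field, including fields of characteristic two.
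\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A quartic double solid is a smooth quartic hypersurface $Y\subset\PP(1,1,1,1,2)$. A Gushel--Mukai (GM) threefold $X$ is a smooth three-dimensional intersection of the cone over $\Gr(2,5)$ with a $\PP^7$ and a quadric. It is ordinary if this $\PP^7$ misses the vertex. Let $V$ be a threefold of either kind, and let $\cE$ be the pullback of the tautological subbundle from $\PP^3$ or $\Gr(2,5)$. The Kuznetsov component is defined by
\[\mathrm D^b(V)=\langle\Ku(V),\cE,\cO_V\rangle.\]
Equivalences are always of Fourier--Mukai type. Over $\C$ this is no restriction \cite[Remark 1.2]{BP}.

Kuznetsov \cite{Ku} conjectured that the two families have the same Kuznetsov components. Zhang \cite{Zh} and Bayer--Perry \cite{BP} showed that over $\C$ one always has $\Ku(Y)\not\simeq\Ku(X)$. We strengthen their theorem in two directions.

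The first replaces $\Ku(V)$ by a coarser invariant, the intermediate Jacobian $J(V)$, and finds all of its isomorphisms. Isomorphisms of intermediate Jacobians are required to respect the origin and the polarization. A GM threefold has an associated Lagrangian subspace $A\subset\bigwedge^3V_6$ \cite{DK1}. The group $\sG=\Aut\Gr(3,V_6)=\mathrm{PGL}_6\rtimes\Z/2$ acts on such subspaces, and its second component is duality.

\begin{theorem}\label{main}
Let each of $V,V'$ be a complex quartic double solid or GM threefold.
\begin{enumerate}
\item If they belong to different families, then $\Isom(J(V),J(V'))=\emptyset$.
\item If both are quartic double solids, then $\Isom(V,V')\to\Isom(J(V),J(V'))$ is bijective.
\item If both are GM threefolds, with Lagrangians $A,A'$, then there is a bijection, compatible with composition,
\[\Isom(J(V),J(V'))/\{\pm1\}\cong\{g\in\sG: gA=A'\}.\]
\end{enumerate}
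\end{theorem}

No genericity is assumed. In particular $\Aut J(Y)=\Aut Y$ for every quartic double solid.

\begin{corollary}\label{cor}
For such $V,V'$ the following are equivalent:
\begin{enumerate}
\item $\Ku(V)\simeq\Ku(V')$;
\item $J(V)\cong J(V')$;
\item $V$ and $V'$ are birational;
\item $V,V'$ are isomorphic quartic double solids, or GM threefolds which are period partners or duals.
\end{enumerate}
\end{corollary}

The second direction removes the assumption on the ground field.

\begin{theorem}\label{anyfield}
Let $Y$ be a quartic double solid and $X$ a GM threefold over an arbitrary field. Then $\Ku(Y)\not\simeq\Ku(X)$.
\end{theorem}

We do not prove an analogue of Theorem~\ref{main} in positive characteristic. The ground field is $\C$ until Section~\ref{sec:p}.

\subsection{Tangent cones to the theta divisor}
Theorem~\ref{main} rests on the following invariant.

\begin{definition}
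Let $(J,\Theta)$ be a principally polarized abelian variety with cotangent space $E$. An irreducible closed subvariety $\Sigma\subset\Theta$ of positive dimension is \emph{admissible} if $\Theta$ has multiplicity $m\in\{2,3\}$ at general points of $\Sigma$, and the tangent cones at these points have no common nonzero singular vector. Let $\sK(J)\subset\Sym^2E$ be the span, over all admissible $\Sigma$, of the equations of these cones if $m=2$ and of their first derivatives if $m=3$.
\end{definition}

\begin{theorem}\label{cones}
Let $K\subset\Sym^2E$ be the conormal space of the period map at $J=J(V)$, as defined in Section~\ref{sec:periods}. For a GM threefold, $\sK(J)=K$. For a quartic double solid, $K^\circ\subset\sK(J)\subset K$, where $K^\circ$ is the hyperplane defined in Section~\ref{sec:Y}.
\end{theorem}

Thus one Jacobian essentially determines the tangent space of the family through it, and Theorem~\ref{main} becomes mostly a problem about graded rings. For the lower bounds, we show that $\Theta$ has negative degree on certain rational curves in the family of Jacobians. For the upper bound, we sweep out $\Theta$ by such curves and use their rigidity.

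\subsection{Prior and related work}
\subsubsection{Kuznetsov components}
Lin and Zhang \cite{LZ} gave a third proof of non-equivalence over $\C$. The two kinds of categories are deformation equivalent \cite{BP,KS}, so no deformation invariant separates them. The equivalence of (1) and (4) in Corollary~\ref{cor} is known \cite{BT,KP,Zh,BP}. Section~\ref{sec:p} uses a Hochschild cohomology computation in the manner of \cite{Ku2}, and a dimension count modelled on Deligne's lifting of K3 surfaces.

\subsubsection{Torelli problems}
Theorem~\ref{main}(1) and the non-birationality of $X$ and $Y$ were conjectured in \cite[Conjectures 1.14, 1.15]{BP}. They are proved for general $X$ in \cite{DIM1}. The generic case of the Torelli theorem for Lagrangians up to duality was conjectured in \cite{DIM1}; see also \cite{DK3}. The Torelli problem for quartic double solids is studied in \cite{Ti1,Vo,De,Cl}, and up to isogeny in \cite{Vo2}. As far as I know, the Torelli theorems there restrict the branch surface and do not determine $\Aut J(Y)$.

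\subsubsection{Theta divisors}
The comparison of tangent cones with the period map goes back to Andreotti and Mayer. Voisin \cite{Vo} studied tangent cones along a five-dimensional component of $\Sing\Theta$ for quartic double solids. Their theta divisor was parametrized by Reye sextics in \cite{Ti2,Cl}, and we reprove this. The four-dimensional singular locus of Section~\ref{sec:G} was predicted in \cite{DIM2}.

\subsection{Organization of the paper}
Section~\ref{sec:periods} sets up both families in common notation, and Section~\ref{sec:degree} proves the degree formula. Sections~\ref{sec:Y} and~\ref{sec:G} give the lower bounds in Theorem~\ref{cones}, and Section~\ref{sec:upper} gives the upper bound. Theorem~\ref{main} is proved in Section~\ref{sec:torelli}. Section~\ref{sec:p} proves Theorem~\ref{anyfield} and can be read independently.

\section{The two families and their periods}\label{sec:periods}
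In this section we compute the differentials of the period map and of certain normal functions.

\subsection{Lagrangian subspaces}
For $v\in V_6$ and $\xi\in V_6^*$ put $F_v=v\wedge\bigwedge^2V_6$ and $F_\xi=\bigwedge^3\ker\xi$. Let $Y^r_A$ and $Y^r_{A^\perp}$ be the loci where $\dim A\cap F_v=r$ and $\dim A\cap F_\xi=r$. We use two facts.
\begin{itemize}
\item If $A$ has no decomposable vectors, then $Y_A^{\ge1}$ is a sextic, its singular locus $Y_A^{\ge2}$ is an integral surface of degree $40$, $Y^3_A$ is finite, and $Y_A^{\ge4}=\emptyset$. The same holds for $A^\perp$ \cite[Theorem B.2]{DK1}.
\item The intermediate Jacobian of a smooth GM variety of dimension $3$ or $5$ depends only on the $\sG$-orbit of its Lagrangian \cite[Theorem 1.1]{DK3}.
\end{itemize}
The surface $Y_A^{\ge2}$ spans $\PP^5$: it is cut out by quintics, so inside a hyperplane its degree would be at most $25$.

For $g\in\fsl(V_6)$ put $p_g(a)=ga\wedge a$. These are the $35$ Pl\"ucker quadrics of $\Gr(3,V_6)$. Their restrictions to $A$ form the tangent space to the orbit of $A$, inside $\Sym^2A^*$.

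\subsection{The families}
We treat two cases at once. Each has an integer $k$, a ten-dimensional space $E$, and a quotient $\sS$ of $\Sym^2E$. An element $s\in\sS$ defines a hypersurface $X_s=\{\fq_s=0\}$ of dimension $2k-1$.
\begin{itemize}
\item[(Y)] $k=2$, $S=\C[x_0,\dots,x_3]$, $E=S_2$, $\sS=S_4$, and $\fq_s=s-w^2$ on $\PP(1,1,1,1,2)$. We write $\fj(s)\subset S$ for the Jacobian ideal.
\item[(G)] $k=3$, $E=\bigwedge^2V_5^*=\bigwedge^3V_5$, $\sS=\Sym^2E$, and $\fq_s=s$ on $G=\Gr(2,V_5)$.
\end{itemize}
Let $U\subset\sS$ be the locus where $X_s$ is smooth, and $\cJ\to U$ the family of intermediate Jacobians $J_s$. In case (G), put $V_6=\C v_0\oplus V_5$ and
\[A(s)=\{v_0\wedge w+s(w): w\in\textstyle\bigwedge^2V_5\}\cong E^*.\]
Then $s\in U$ if and only if $A(s)$ has no decomposable vectors, and $A(s)$ is the Lagrangian of the GM fivefold $X_s$ \cite[\S3]{DK1}. Every Lagrangian without decomposable vectors is equivalent to some $A(s)$. So the intermediate Jacobian of every GM threefold is some $J_s$. For the cohomology of GM varieties we refer to \cite{DK2}.

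Let $Z_s=\{\fq_s+y^2=0\}$, where $y$ is a new variable of the same degree as $E$. For $e\in E$, the section $\{y=e\}$ of $Z_{s'}$ is $X_{s'+e^2}$. In case (G), $Z_s$ is a GM sixfold. In case (Y) it has two quotient singularities, which miss these sections. Let $H_s\subset H^{2k}(Z_s,\Q)$ be the part anti-invariant under $y\mapsto-y$. It is of K3 type. With $\Omega$ the twisted volume form of the ambient variety, put
\[\omega_e=\Res\frac{e\,\Omega}{\fq_s^k}\in H^{k,k-1}(X_s),\qquad \Omega_s=\Res\frac{\Omega\,dy}{(\fq_s+y^2)^k}\in H_s^{k+1,k-1}.\]

\begin{lemma}\label{ivhs}
Let $s\in U$.
\begin{enumerate}
\item The map $e\mapsto\omega_e$ identifies $E$ with the cotangent space of $J_s$. The map $u\mapsto\nabla_u\Omega_s$ from $\sS$ to $H_s^{k,k}$ is onto.
\item Let $K_s\subset\Sym^2E$ be the annihilator of the image of the differential $d\wp_s:\sS\to\Sym^2E^*$ of the period map. In case \textup{(Y)}, $K_s$ is the preimage of $\fj(s)_4$. In case \textup{(G)}, $K_s=\{p_g|_{A(s)}\}\cong\fsl(V_6)$.
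\item The ring $\Sym E/(K_s)$ is Artinian Gorenstein with socle in degree $4$. The tensors $d\wp_s(u)$ have no common kernel in $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (Y), Griffiths' residue calculus gives (1) and $d\wp_s\ne0$. In case (G), Bott's theorem shows that for $i,t>0$ the only nonzero groups $H^i(\Omega^p_G(t))$ are $H^1(\Omega^3_G(2))$ and $H^1(\Omega^4_G(3))$. Resolve $\Omega^p_G(\log X_s)$ by its pole order complex, and do the same for its twist by $\cO(-1)$, which computes $H_s$. The obstructions to surjectivity of the residue maps lie in groups $H^i(\Omega^p_G(t))$ with $t>0$ and either $i\ge2$ or $(i,p)=(1,5)$. So linear, cubic and quadratic forms surject onto $H^{3,2}(X_s)$, $H^{2,3}(X_s)$ and $H^{3,3}_s$. Since $h^{3,2}=10$, we again get (1) and $d\wp_s\neq0$.

Let $K'$ be the space proposed in (2). The ring $\Sym E/(K')$ is Gorenstein with socle in degree $4$. In case (Y) it is the even part of $S/\fj(s)$. In case (G) it is an Artinian reduction of the coordinate ring of $\Gr(3,6)$, with Hilbert function $(1,10,20,10,1)$.

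The form $\langle\nabla_{e_1e_2}\omega_{e_3},\omega_{e_4}\rangle$ is symmetric in $e_3,e_4$. It is symmetric in $e_1,e_2,e_3$ by the formula for $\omega_e$. So it is a nonzero functional on $\Sym^4E$. It kills $K'\cdot\Sym^2E$, because $J_s$ is constant along orbits. Hence it is the socle functional, and (2) and (3) follow by duality.
\end{proof}

\subsection{Normal functions}
Let $\eta\in H_{s'}$ be a nonzero integral Hodge class. In case (Y), $H_{s'}$ is a Tate twist of the primitive cohomology of the surface $\{s'=0\}$. There we take $\eta=D^+-D^-$, where $D$ is a divisor on that surface and $D^\pm=\{x\in D,\ w=\pm y\}$. Define a symmetric map $q_\eta:E\to E^*$ by
\[q_\eta(e_1,e_2)=\langle\eta,\nabla_{e_1e_2}\Omega_{s'}\rangle .\]
It is nonzero by Lemma~\ref{ivhs}. So the local Hodge locus of $\eta$ is a smooth hypersurface with conormal vector $q_\eta$.

If $s=s'+e^2\in U$, then $\eta$ is cohomologically trivial on $X_s$ and has an Abel--Jacobi invariant $\nu(\eta,e)\in J_s$. The involution $y\mapsto-y$ shows that $2\nu(\eta,0)=0$. A variation of $(s',\eta,e)$ that fixes $s$ is given by $\dot e\in E$ with $q_\eta(e,\dot e)=0$.

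\begin{lemma}\label{AJ}
Along such a variation, $\dot\nu=q_\eta(\dot e)$ up to a universal nonzero constant. These derivatives therefore fill out $q_\eta(E)\cap\ker e\subset E^*$.
\end{lemma}

\begin{proof}
Put $z=y-e$, so that $Z_{s'}=\{\fq_s+2ez+z^2=0\}$. For $m\in E$, the class
\[\varphi_m=\Res_{Z_{s'}}\frac{m\,\Omega\,dz}{z(\fq_s+2ez+z^2)^k}\in F^{k+1}H^{2k}(Z_{s'}\setminus X_s)\]
has residue $\omega_m$ along $X_s$. So, up to a constant, $\nu(\omega_m)$ is the period of $\varphi_m$ over a cycle in $Z_{s'}\setminus X_s$ representing $\eta$. With $s$ fixed, the derivative of $\varphi_m$ in the direction $\dot e$ is $2\nabla_{m\dot e}\Omega_{s'}$.
\end{proof}

Let $\cJ^\theta$ be the $\cJ$-torsor of translates of the theta divisor. It carries a universal theta divisor $\Theta$ and a finite \'etale doubling map $\cJ^\theta\to\cJ$, written $x\mapsto2x$. A local choice of symmetric theta divisor identifies these with $\cJ$, that divisor, and multiplication by $2$. The theta function satisfies the heat equation $\partial_u\theta=\Delta_u\theta$, where $\Delta_u$ is the second order operator with constant coefficients given by $d\wp_s(u)$.

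\begin{lemma}\label{heat}
Let $B$ be a connected manifold and $x:B\to\Theta$ a holomorphic map such that $B\to U$ is generically submersive. Suppose that $\Theta_s$ has multiplicity $m\ge2$ at $x(b)$ for general $b$, with leading term $f_m\in\Sym^mE$. Then $f_m$ is invariant under translation by $dx(T_bB_s)$, and its derivatives of order $m-2$ lie in $K_s$.
\end{lemma}

\begin{proof}
Differentiate the identities $(\partial^\alpha\theta)(x(b))=0$. For $|\alpha|=m-1$, do so along $B_s$. For $|\alpha|=m-2$, do so in any direction and use the heat equation.
\end{proof}

\section{The theta divisor along a Lefschetz pencil}\label{sec:degree}
In this section we prove an analogue of the height formula for sections of an elliptic surface.

Let $\cX\to\PP^1$ be a smooth projective $2k$-fold with $\delta$ singular fibres, each having one node, and with $X_\infty$ smooth. Assume that the middle cohomology $\mathbb V$ of a smooth fibre is torsion-free of level one. Assume that the vanishing cycles $v_1,\dots,v_\delta$ are primitive and generate $\mathbb V$. Let $\bar E$ be the canonical extension of the Hodge bundle $H^{k,k-1}$. By \cite{Zu2},
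\begin{equation}\label{zucker}
\deg\bar E-\operatorname{rk}\bar E\le h^0(\bar E(-2))\le h^{k+1,k-1}(\cX).
\end{equation}

\begin{proposition}\label{degree}
Let $\eta\in H^{2k}(\cX,\Z)$ be a Hodge class that vanishes on the fibres, with normal function $\nu$. Suppose that on $\cX\setminus X_\infty$ it reduces modulo $2$ to the middle Wu class. Then $\nu=2x$ for a unique section $x$ of $\cJ^\theta$. The bundle $x^*\cO(\Theta)$ extends to a line bundle $L$ on $\PP^1$ with
\[\deg L=\tfrac18\bigl(4\deg\bar E-\delta+|\eta^2|\bigr).\]
If the leading Taylor term of $\theta$ at $x(t)$ has degree $m\geq0$ for general $t$, then it is a section of $\Sym^m\bar E\otimes L$.
\end{proposition}

\begin{proof}
\emph{Step 1: the section.} Symmetric theta divisors correspond to quadratic refinements $Q:\mathbb V\to\Z/2$ of the intersection form. Choose a lift $a\in\mathbb V_{\mathbb R}$ of $\nu$. Translating the divisor of $Q$ by $a/2$ gives a half of $\nu$. For $b\in\mathbb V$, the pairs $(Q,a)$ and $(Q+\langle b,\cdot\rangle,a+b)$ give the same half. Continuation around the $i$th critical value changes $a$ by $n_iv_i$ for some integer $n_i$, and changes $Q$ by $(Q(v_i)+1)\langle v_i,\cdot\rangle$. So we need $Q(v_i)=n_i+1$ for all $i$. At most one $Q$ satisfies this. It exists provided the quadratic form
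\[(m_i)\longmapsto\sum m_i(n_i+1)+\sum_{i<j}m_im_j\langle v_i,v_j\rangle\pmod2\]
vanishes whenever $\sum m_iv_i=0$. In that case the corresponding sum of thimbles closes up to a cycle $\gamma\subset\cX\setminus X_\infty$. Modulo $2$ we have $\eta\cdot\gamma=\sum m_in_i$. Perturbing the paths gives $\gamma^2=\sum m_i^2+\sum_{i<j}m_im_j\langle v_i,v_j\rangle$. Wu's formula says that these two numbers agree.

\emph{Step 2: the extension.} Let $t$ be a local parameter at a critical value. As $v_i$ is primitive, we may choose $a$ with $n_i=0$, and a symplectic basis starting with $v_i$. The period matrix $\tau$ is holomorphic at $t=0$ except for a term $(\log t)/2\pi i$ in $\tau_{11}$. In normalized coordinates, $a/2$ is a holomorphic vector $z(t)$ \cite{Zu1}. The form $Q$ is monodromy invariant, so its characteristic has $\epsilon_1=\frac12$. Since $\frac12(n+\frac12)^2-\frac18$ is a nonnegative integer for all $n\in\Z$,
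\[\theta[\epsilon,\epsilon'](\tau(t),z(t)+y)=t^{1/8}\tilde\theta(t,y)\]
with $\tilde\theta$ holomorphic. Define $L$ by using $\tilde\theta$ as a local equation. The $dy_j$ are a frame of $\bar E$, which gives the last assertion.

\emph{Step 3: the degree.} Use the standard metric
\[\|\theta\|^2=(\det\operatorname{Im}\tau)^{1/2}\exp\bigl(-2\pi\,{}^t(\operatorname{Im}z)(\operatorname{Im}\tau)^{-1}\operatorname{Im}z\bigr)|\theta|^2 .\]
Its Chern form along $x$ is half the Chern form of the Hodge metric on $\det\bar E$, plus the semipositive form $\pm\frac18\langle da\wedge da\rangle$. The first term integrates to $\frac12\deg\bar E$. The closed form $da$ represents the Leray component of $\eta$. At a critical value $a$ tends to an invariant vector, with error $O(1/|\log|t||)$, so there are no boundary terms. Hence the second term integrates to $\frac18|\eta^2|$. Finally, at each critical value the frame of $L$ has squared norm comparable to $|t|^{1/4}|\log|t||^{1/2}$. This contributes $-\frac18$.
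\end{proof}

By uniqueness, the sections $x$ on the general curves below fit together over a dense open subset of the parameter space. As sections of a finite \'etale cover, they extend wherever $X_s$ is smooth.

\begin{corollary}\label{pencilY}
In case \textup{(Y)}, let $\Gamma\subset\PP^3$ be a smooth connected curve of even degree $d$ and genus $g$, cut out by cubics. Let $s'(t)\in H^0(I_\Gamma(4))$ be general and quadratic in $t$, and let $e(t)\in E$ be general and linear in $t$. Then Proposition~\ref{degree} applies to the family $X_{s'+e^2}$ and the cycle $\Gamma^+-\Gamma^-$, with
\[\bar E=E\otimes\cO(3),\qquad\deg L=2d-g-11.\]
\end{corollary}

\begin{proof}
The pairs $(s',e)$ for which $s'+e^2$ is singular at a point of $\Gamma$ have codimension at least $2$. Off $\Gamma$, the system $|I_\Gamma(4)|$ separates points and tangent vectors. By the usual biduality argument, $\cX$ is a Lefschetz fibration. It is a double cover of $\PP^3\times\PP^1$ branched in a divisor $B$ of bidegree $(4,2)$, and $\delta=2\cdot108$.

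By the Lefschetz theorem for cyclic covers, $H_3(\cX,\Z)=0$ and $H_4(\cX,\Z)$ surjects onto $H_4(\PP^3\times\PP^1,\Z)$. Hence $H_3(\cX\setminus X_\infty,\Z)=0$, and the vanishing cycles generate. They are conjugate in the universal family, so they are primitive. Let $H$ be the hyperplane class. Off $X_\infty$ we have $c(\cX)\equiv(1+H)^4\equiv1$ and $\eta\equiv dH^2\equiv0$ modulo $2$.

The periods of $\omega_e$ grow at most logarithmically at a node, and $\omega_e$ vanishes to order $3$ at $t=\infty$. So $E\otimes\cO(3)\subset\bar E$. Moreover $h^{3,1}(\cX)=h^1(T(-\log B)(-2,-1))=h^0(\cO_B(2,1))=20$. Equality follows from \eqref{zucker}.

Let $\alpha^\pm\cong\Gamma\times\PP^1$ be swept out by $\Gamma^\pm$. Put $z=c_1(\cO(2,1))$ and $n=c_1(N_{\Gamma/\PP^3})$. The normal bundle of $\alpha^\pm$ has Chern class $(1+n)(1+z)/(1+2z)$. Thus $(\alpha^\pm)^2=2z^2-nz=4d-2g+2$. Since $(\alpha^++\alpha^-)^2=0$, we get $\eta^2=16d-8g+8$.
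\end{proof}

\begin{corollary}\label{pencilG}
In case \textup{(G)}, let $\eta\in H_{s'}$ be an integral Hodge class with $\eta^2=-20$ and $\eta\equiv\sigma_1^3+\sigma_1\sigma_{11}\pmod2$. For general $e$, Proposition~\ref{degree} applies to the pencil $y=te$ on $Z_{s'}$, with
\[\bar E=\cO(3)\,e\oplus\cO(1)^{\oplus9},\qquad L=\cO(-2).\]
In particular $x\in\Theta$, and the differential of $\theta$ at $x$ lies in $\C e$.
\end{corollary}

\begin{proof}
This is a Lefschetz pencil of hyperplane sections, and $H_5(Z_{s'},\Z)=0$. So the vanishing cycles generate and are conjugate, hence primitive. The base locus is a GM fourfold. The Euler numbers in dimensions $6,5,4$ are $32,-12,28$, so $\delta=84$. Also $h^{4,2}(\cX)=2$. The Wu class is $c_1c_2$. Off $X_\infty$ it equals $c_1(G)c_2(G)=5\sigma_1(11\sigma_1^2+\sigma_{11})$ modulo $2$.

Put $r=1/t$. For $m\in E\oplus\C y$, let $\psi_m(r)$ be the double residue of $m\,\Omega\,dy/\bigl((s'+y^2)^3(e-ry)\bigr)$. It is holomorphic at $r=0$. We have $\omega_m=\pm r\psi_m$ for $m\in E$, and $\psi_e=r\psi_y$. The class $\psi_y(0)$ is invariant under $y\mapsto-y$, which acts by $-1$ on $H^5(X_\infty)$. So it vanishes. This gives $\cO(3)e\oplus\cO(1)^9\subset\bar E$, and \eqref{zucker} gives equality.
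\end{proof}

\section{Triple points for quartic double solids}\label{sec:Y}
In this section we work in case (Y). Let $I_{\rm Ver}=\ker(\Sym^2E\to S_4)$, an irreducible $\mathrm{GL}_4$-module of dimension $20$. Let $K_s^\circ$ be the preimage of $\fsl_4\cdot s$. It has dimension $35$.

\begin{proposition}\label{lowerY}
For every $s\in U$ we have $K_s^\circ\subset\sK(J_s)$. There is an admissible subvariety along which the tangent cones are irreducible, with singular loci of dimension $5$ in $E^*$.
\end{proposition}

We need Harrison's description \cite{Ha} of forms with a given Jacobian ideal.

\begin{lemma}\label{ST}
A smooth form $f$ of degree at least $3$ is a sum $f_1+\dots+f_r$ of forms in disjoint sets of variables, such that every form whose partials are linear combinations of those of $f$ equals some $\sum\lambda_if_i$.
\end{lemma}

\begin{proof}
Such forms correspond to endomorphisms that are self-adjoint for the polarization of $f$. These form a commutative algebra. If $M^2=0$, then $f$ is singular along the image of $M$. So the algebra is reduced, hence equal to $\C^r$.
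\end{proof}

Fix a smooth conic $\Gamma=\{x_0=a=0\}$, and write
\[s'=x_0c-ab,\qquad s=e^2-ab+x_0c,\]
with $c\in S_3$ and $a,b\in\C[x_1,x_2,x_3]_2$. Write $[f]$ for $f\in E$ regarded as a generator of $\Sym E$. Put $z_i=[x_0x_i]$ and $\rho(f)=z_0[f]-f(z)\in I_{\rm Ver}$. Let $N=x_0S_1+\langle a,b,e\rangle$. Define $\bc\in\Sym^3N$ by
\begin{equation}\label{cubic}
z_0\bc=\rho(e)^2-\rho(a)\rho(b)-s(z).
\end{equation}
Explicitly, $\bc=z_0([e]^2-[a][b])-2[e]e(z)+[a]b(z)+[b]a(z)-c(z)$.

Suppose that $s$ and its section by $x_0=0$ are smooth. Then $a,b,e$ are independent modulo $x_0$ and have no common zero in that plane. The derivatives of $\bc$ in $[e],[a],[b]$ are $2\rho(e),-\rho(b),-\rho(a)$. By \eqref{cubic}, the derivative in $z_j$ maps to $\delta_{j0}s-x_0\partial_js\in S_4$. So all first derivatives lie in $K_s$. By \eqref{cubic} again, $\bc$ has no singular point with $z_0\ne0$. Hence
\begin{equation}\label{singc}
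\Sing\bc=\{z=0,\ [e]^2=[a][b]\},
\end{equation}
and $\bc$ is irreducible.

\begin{lemma}\label{algY}
Let $b,e,c$ be general, and let $K(c)=\lim_{\lambda\to\infty}K_{e^2-ab+\lambda x_0c}$.
\begin{enumerate}
\item No nonzero $f\in\Sym^4N$ has all its second derivatives in $K(c)$.
\item No nonzero $f\in\Sym^3N$ has all its first derivatives in $K(c)$ for every general $c$.
\item If $f\in\Sym^3(x_0S_1+\C a)$ has all its first derivatives in $K(c)$, then $f\in\C\,c(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Subscripts on $c$ denote derivatives, and bars denote reduction modulo $x_0$. We have $\fj(x_0c)=(x_0c_1,x_0c_2,x_0c_3,c+x_0c_0)$. The partials of $\bar c$ have no linear syzygy. With Euler's formula, this shows that $\fj=\fj(x_0c)_4$ has dimension $16$, so that $K(c)$ is its preimage. It also shows:
\[\text{(A) }\ \bar\fj=\bar S_1\bar c;\qquad\text{(B) }\ x_0g\in\fj\Rightarrow\bar g\in\fj(\bar c);\qquad\text{(C) }\ x_0^2g\in\fj\Rightarrow g\in\langle c_0,\dots,c_3\rangle.\]
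Put $\mathfrak n=\langle a,b,e\rangle$. The maps $\Sym^2\mathfrak n\to\bar S_4/\bar S_1\bar c$ and $\mathfrak n\to\bar S_2/\fj(\bar c)$ are injective. Indeed, this holds for $\langle x_1x_2,x_1x_3,x_2x_3\rangle$ and the Fermat cubic. So by (A), in all three cases
\[f=g(z)+\textstyle\sum[n_i]g_i(z),\]
where the $n_i$ are a basis of $\mathfrak n$. Note that $r=1$ in Lemma~\ref{ST} for a general cubic $c$.

(1) By (C) and Lemma~\ref{ST}, each $g_i$ is a multiple of $c$. So $f=g(z)+[n]c(z)$ with $n\in\mathfrak n$. By (B), $\bar n\bar c_{jl}\in\fj(\bar c)$ for all $j,l$. Macaulay duality gives $\bar n\in\fj(\bar c)$, so $n=0$. Now (C) makes every partial of $g$ a multiple of $c$, so $g=0$.

(2) By (C), each $g_i$ is a polar of every general cubic, so it is zero. Then $g$ is a multiple of every general cubic.

(3) Here $f=g(z)+[a]g_1(z)$, and $g_1$ is a polar of $c$. The linear forms $l$ with $\bar al\in\fj(\bar c)$ are those vanishing at a certain point $p$ of the plane. By (B), $g_1$ is singular at $p$. The map $\bar a\mapsto p$ is linear and onto, so for a general pair $(a,c)$ the point $p$ is not on the Hessian of $c$. Thus $g_1=0$ and $g\in\C c$.
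\end{proof}

\begin{proof}[Proof of Proposition~\ref{lowerY}]
For a conic, Corollary~\ref{pencilY} gives $\Sym^m\bar E\otimes L=\Sym^mE\otimes\cO(3m-7)$. So $\Theta_s$ has multiplicity $m\ge3$ at $x(s',e)$.

\emph{Step 1: the general tangent cone.} Let $\mathrm{GL}_4$ move $\Gamma$. The resulting tangent vectors at $s'$ form the space $(x_0,a,b,c)_4$. This is a hyperplane, because $(x_0,a,b,c)$ is a complete intersection with socle in degree $4$. So $q_\eta$ is its socle pairing, with kernel $(x_0,a,b)_2$. By Lemma~\ref{AJ}, $N$ is the conormal space to the locus swept out by $x$ in $J_s$. By Lemma~\ref{heat}, the leading term lies in $\Sym^mN$ and its derivatives of order $m-2$ lie in $K_s$. Lemma~\ref{algY}(1) and semicontinuity give $m=3$.

Give $e$ weight $1$ and $s'$ weight $2$. The rational map $(s',e)\mapsto[f_3]$ is given by a weighted homogeneous polynomial map $\mathbf f$ with coprime components. Its weight is at most $2$, since on a general curve $f_3$ is a section of $\Sym^3E\otimes\cO(2)$. So $\mathbf f=\mathbf f'(b,e)+\mathbf f''(c)$ with $\mathbf f''$ linear. Scaling $c$ to infinity shows that $\mathbf f''(c)$ has its derivatives in $K(c)$ and lies in $\Sym^3N$ for all general $b,e$. By Lemma~\ref{algY}(3), $\mathbf f''=\lambda c(z)$ for a constant $\lambda$. Then $\mathbf f+\lambda\bc$ does not depend on $c$, and it vanishes by Lemma~\ref{algY}(2).

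\emph{Step 2: all tangent cones.} Thus $f_3=\phi\,\bc$, where $\phi$ is a section of a line bundle over the locus where $s$ is smooth. On a general curve, $f_3$ and $\bc$ both have degree $2$ and $\bc$ has no zero. So the zero divisor of $\phi$ misses a general curve, and is empty. Hence $\bc$ is the tangent cone for every smooth $s$.

\emph{Step 3: the span.} Fix $s\in U$, a general plane $x_0=0$, and two bitangents $l_1,l_2$ of the plane section. On the del Pezzo surface above the plane, suitable lines over $l_1,l_2$ form a fibre of a conic bundle. A general fibre gives an expression $s=e^2-ab+x_0c$ with $a$ smooth. The fibres map to the conics $a+2\lambda e+\lambda^2b$, so $l_1l_2\in N$.

Each irreducible family of such expressions that dominates the space of planes gives an admissible subvariety, by \eqref{singc}. The products $l_1l_2$ span $\bar S_2$, and $\rho$ kills $x_0S_1$. So $\sK(J_s)\supset\rho(E)$ for every general plane. By irreducibility, $\sK(J_s)\supset I_{\rm Ver}$. The image of $\sK(J_s)$ in $S_4$ contains $x_0\partial_js$ for $j\ne0$. As the plane varies, these elements span $\fsl_4\cdot s$.
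\end{proof}

\section{Double points for Gushel--Mukai varieties}\label{sec:G}
In this section we work in case (G).

\begin{proposition}\label{lowerG}
For every $s\in U$ there is an admissible subvariety of $\Theta_s$ along which the tangent cones are quadrics of rank $6$ spanning $K_s$.
\end{proposition}

Suppose $\xi(v)\ne0$, so that $\bigwedge^3V_6=F_v\oplus F_\xi$. Let $\mathcal U_r$ be the set of Lagrangians for which $I=A\cap F_v$ and $I'=A\cap F_\xi$ both have dimension $r$. Such an $A$ is given by an orthogonal pair $(I,I')$ and a symmetric isomorphism $\beta:I'^\perp/I\to I^\perp/I'$:
\[A=\{(a,a')\in I'^\perp\oplus I^\perp\subset F_v\oplus F_\xi:\ \beta(a)=a'\}.\]
So $\mathcal U_r$ is smooth and irreducible, of codimension $r(r+1)$. Let $\Psi=p_g$, where $g$ is the traceless part of $v\otimes\xi$. On $A$ it is a nonzero multiple of $\beta$. For $r=2$ it has rank $6$ and kernel $I\oplus I'$.

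\begin{lemma}\label{algG}
For general $A\in\mathcal U_2$, every quadric $p_g|_A$ whose kernel contains $I\oplus I'$ is a multiple of $\Psi$.
\end{lemma}

\begin{proof}
The condition is $g(I\oplus I')\subset A$, and one example suffices. Modulo $v\otimes\xi$, write $g=(u,h,\lambda)\in\ker\xi\oplus\fsl(\ker\xi)\oplus(\ker\xi)^*$. Identify $F_v$ and $F_\xi$ with $\bigwedge^2\ker\xi$ and its dual. The condition becomes
\[(ha,\ u\wedge a)\in A\quad(a\in I),\qquad(\lambda\wedge a',\ ha')\in A\quad(a'\in I').\]
Take a basis $b_i$ of $\ker\xi$ graded by $i\in\Z/5$, with dual basis $b^i$. Let $I$ and $I'$ be spanned by
\[a_1=b_{02}+b_{34},\quad a_2=b_{03}+b_{21};\qquad a_1'=b^{13}+b^{04},\quad a_2'=b^{42}+b^{01}.\]
Choose a graded $\beta$ with $\beta(b_{23},b_{23})\ne0$. We may take $g$ homogeneous of degree $j$, with $hb_i=h_ib_{i+j}$. The substitution $i\mapsto-i$ reduces us to $j=0,1,2$.

\emph{Degree $0$.} The equations $u\wedge a_1\wedge a_2=0$ and $\lambda\wedge a_1'\wedge a_2'=0$ give $u=\lambda=0$. So $h$ preserves $I$ and $I'$. This forces all $h_i$ to be equal, hence zero.

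\emph{Degree $1$.} The equation $u\wedge a_1\wedge a_1=0$ gives $u=0$. So $hI\subset I$, which gives $h_2=h_0$, $h_3=0$ and $h_4=2h_0$. Then
\[ha_1'=-h_0(b^{03}+b^{12}),\qquad ha_2'=(h_1+2h_0)b^{14},\qquad\lambda\wedge a_2'\in\C b_{23}.\]
Pairing $\beta(\lambda\wedge a_2')=ha_2'$ with $b_{23}$ gives $\lambda=0$. Then $hI'\subset I'$, so $h=0$.

\emph{Degree $2$.} The equation $\lambda\wedge a_2'\wedge a_2'=0$ gives $\lambda=0$. So $hI'\subset I'$, which gives $h_2=0$, $h_4=h_3$ and $h_0=2h_3$. Then
\[ha_1=h_3(b_{04}-b_{13}),\qquad ha_2=(h_0+h_1)b_{23},\qquad u\wedge a_2\in\C b^{14}.\]
Pairing $\beta(ha_2)=u\wedge a_2$ with $b_{23}$ gives $h_0+h_1=0$, and so $u=0$. Then $hI\subset I$, so $h=0$.
\end{proof}

Consider triples $(s,v,\xi)$ with $v\notin V_5$, $\xi(v)\ne0$ and $A(s)\in\mathcal U_r$, where $v,\xi$ are taken up to scale. Let $\cB$ consist of those with $r=2$ and $s\in U$. Let $\cC$ consist of those with $r=3$ and $s\in\sS$. Both are smooth and irreducible. Write $v=v_0+u$, $\ker\xi=V_4\oplus\C(v_0+u')$ and $P_u(w)=u\wedge w\wedge w$. Then
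\[I=\ker(s-P_u),\qquad I'=\ker\bigl((s-P_{u'})|_{\wedge^2V_4}\bigr).\]

For $(s',v,\xi)\in\cC$ with $s'\in U$, the quadrics $y^2+s'-P_u$ and $y^2+(s'-P_{u'})|_{\wedge^2V_4}$ have ranks $8$ and $4$. Intersect their maximal linear subspaces with the cones over $G$ and over $\Gr(2,V_4)$ respectively. The differences of the two rulings give Hodge classes $\eta_1,\eta_2\in H_{s'}$, each defined up to sign. Over $\cB$, the same construction without $y$ gives homologically trivial cycles on $X_s$. A tilde will denote a connected finite \'etale cover obtained by choosing the rulings.

\begin{lemma}\label{classes}
A general point of $\cC$ has $s'\in U$. There $\eta=\eta_1+\eta_2$ satisfies the hypotheses of Corollary~\ref{pencilG}. The maps $q_{\eta_1}$ and $q_{\eta_2}$ have images $A(s')\cap F_v$ and $A(s')\cap F_\xi$.
\end{lemma}

\begin{proof}
Take a general $\Pi_1=\PP^6\subset\PP^9$ and a general $\Pi_2=\PP^4\subset\PP(\bigwedge^2V_4)$. The smooth threefolds $T_i=G\cap\Pi_i$ meet transversally in two points. These are the zeros of $P_{u'}$ on the line $\Pi_1\cap\Pi_2$, where $u'\notin V_4$. Choose linear forms with $m_2^2-m_1^2=P_{u'}$ on this line. Choose $s'$ general subject to
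\[s'|_{\Pi_1}=-m_1^2,\qquad s'|_{\Pi_2}=P_{u'}-m_2^2.\]
A singular point of $X_{s'}$ on $T_i$ lies on the surface $m_i=0$ and imposes three conditions on $s'$. So $s'\in U$ by Bertini. Both coranks are at least $3$, hence equal to $3$. We obtain a point of $\cC$.

Here $\eta_i=T_i^+-T_i^-$, where $T_i^\pm=\{y=\pm m_i\}$ lies over $T_i$. So $\eta\equiv[T_1]+[T_2]=\sigma_1^3+\sigma_1\sigma_{11}$ modulo $2$. We have $m_1=m_2$ at one of the two points and $m_1=-m_2$ at the other, so $\eta_1\eta_2=0$. Let $c$ be the Chern class of $N_{T_i/G}$, which is $\cO(1)^3$ or $\cE^*\oplus\cO(1)$. The normal bundle of $T_i^\pm$ has Chern class $c\,(1+\sigma_1)/(1+2\sigma_1)$. Therefore
\[\eta_i^2=\int_{T_i}\bigl(2c_3-4c_2\sigma_1+8c_1\sigma_1^2-16\sigma_1^3\bigr)=-10\]
for both $i$. These properties are preserved under deformation.

The class $\eta_1$ stays Hodge as long as $v$ deforms to a point of $Y^3_A$. Hence $q_{\eta_1}$ lies in $\Sym^2(A\cap F_v)$ and annihilates every $p_g$. It is nonzero. If its rank were less than $3$, it would be a product $(v\wedge w)(v\wedge w')$ with $w\wedge w'=0$ in $\bigwedge^4(V_6/v)$. Then $\langle w,w'\rangle$ would contain a decomposable vector, and so would $A$. The argument for $\eta_2$ is dual.
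\end{proof}

\begin{lemma}\label{moves}
Let $\mathcal Y=\{(s',v,\xi,e)\in\cC\times E:(s'+e^2,v,\xi)\in\cB\}$. Every fibre of $\mathcal Y\to\cB$ is irreducible of dimension $4$, and its vectors $e$ span $N=(I\oplus I')^\perp\subset E$.
\end{lemma}

\begin{proof}
By the description of $A=A(s)$ in terms of $\beta$, the members of $\mathcal U_3$ that meet $A$ in a hyperplane $\ker e$ correspond to the points of the smooth quadric $\{\beta^{-1}(e)=0\}\subset\PP(N)$. Such a member equals $A(s-e^2)$ exactly when $\beta'(e)=1$. Here $\beta'$ is the inverse of the form $s-P_{u'}$ on $\bigwedge^2V_4/I'$.

As $I$ has no decomposable vector, $\dim I\cap\bigwedge^2V_4\le1$. So the image of $N$ in $(\bigwedge^2V_4/I')^*$ has dimension at least $3$, and $\beta'|_N$ has rank $2$, $3$ or $4$. It is therefore not a square modulo the rank $6$ form $\beta^{-1}$. Thus the fibre is an irreducible double cover of an open subset of the quadric.
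\end{proof}

\begin{proof}[Proof of Proposition~\ref{lowerG}]
\emph{Step 1: singular points.} Corollary~\ref{pencilG} gives a half $x\in\Theta$ of $\nu(\eta,e)$ over the part of $\tilde\cC\times E$ where $s'$ and $s$ are smooth. On $\tilde{\mathcal Y}$, the function $\nu$ is pulled back from the Abel--Jacobi map of $\tilde\cB$. By Lemma~\ref{moves}, $x$ descends to $\tilde\cB$. The differential of $\theta$ at $x$ is proportional to every general $e$ in the fibre, so it vanishes.

\emph{Step 2: the general tangent cone.} Over $U$, the variety $\cC$ has dimension $53$ and finite fibres. So it is generically the transversal intersection of the Hodge loci of $\eta_1$ and $\eta_2$. Its variations fixing $s$ are the $\dot e$ with $q_{\eta_1}(e,\dot e)=q_{\eta_2}(e,\dot e)=0$. By Lemmas~\ref{AJ} and~\ref{classes}, their images in $E^*$ fill out $I\oplus I'$. By Lemmas~\ref{heat} and~\ref{algG}, all derivatives of order $m-2$ of the leading term are multiples of $\Psi$. Since $\Psi$ is not a square, $m=2$. So $f_2=\phi\Psi$, where $\phi$ is a nonzero section of a line bundle on $\tilde\cB$.

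\emph{Step 3: $\phi$ has no zeros.} Consider a general pencil $s'+t^2e^2$. By Corollary~\ref{pencilG}, $f_2|_{\ker e}$ is a section of the trivial bundle $\Sym^2(\cO(1)^9)(-2)$. It is not identically zero, since $\Psi$ has rank $6$. So $f_2\ne0$ at every smooth member with $t$ finite, including $t=0$. For a general point of $\tilde\cC$, the zero divisor of $\phi$ in $E$ thus misses both the origin and a general line through it. It is therefore empty.

Suppose that $D\subset\cB$ is the image of a component of $\{\phi=0\}$. By what we have shown, its preimage in $\mathcal Y$ is a union of fibres of $\mathcal Y\to\cC$. So $D$ is tangent to $e\cdot E\subset\sS$ for every $e$ as in Lemma~\ref{moves}, and hence to $N\cdot E$.

The stabilizer of $V_5$ preserves $D$ and is transitive on the pairs $(v,\xi)$. Fixing a pair, we obtain a prime divisor in $\mathcal U_2$ tangent to $N\cdot E$. This space contains the tangent spaces to the fibres of both maps $A\mapsto I$ and $A\mapsto I'$, and those fibres are irreducible. So the divisor is the preimage of a divisor $D_1\subset\Gr(2,F_v)$, and also of a divisor $D_2\subset\Gr(2,F_\xi)$. For $I'\notin D_2$, the ample divisor $D_1$ then misses $\Gr(2,I'^\perp)$. This is impossible.

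\emph{Step 4: the span.} For any $s\in U$, the fibre $\cB_s$ is dense in $Y_A^{\ge2}\times Y_{A^\perp}^{\ge2}$. Both surfaces span their projective spaces, so the quadrics $\Psi$ span $K_s$. This space has no base point. So the closure of the image of a component of $\tilde\cB_s$ is admissible.
\end{proof}

\begin{corollary}\label{indec}
In both cases, every $J_s$ is indecomposable and is not the Jacobian of a curve.
\end{corollary}

\begin{proof}
Take $\Sigma$ from Proposition~\ref{lowerY} or~\ref{lowerG}. Its tangent cones are irreducible, so its general points lie on a single component of $\Theta_s$. If $J_s$ were a product, this component would be stable under a nonzero abelian subvariety, contradicting admissibility. At these points $\Sing\Theta_s$ has dimension at most $5$. For a curve of genus $10$, it has dimension at least $6$ at each of its points.
\end{proof}

This recovers the irrationality of these threefolds; compare \cite{Vo,CC}.

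\section{Tangent cones are conormal to the period map}\label{sec:upper}
In this section we finish the proof of Theorem~\ref{cones}.

\begin{theorem}\label{upper}
In both cases, $\sK(J_s)\subset K_s$ for every $s\in U$.
\end{theorem}

Let $\mathcal H$ be a connected component of the space of Hodge classes $(s',\eta)$. In case (G), take the one containing the classes of Lemma~\ref{classes}. In case (Y), take $s'=\det M$ for a general $4\times4$ matrix $M$ of linear forms, and $\eta=\Gamma^+-\Gamma^-$. Here $\Gamma$ is the sextic of genus $3$ on which the first three rows of $M$ drop rank.

The space $\mathcal H$ is smooth, and it is algebraic and finite over $U$ \cite{CDK}. Let $\mathcal D\subset\sS$ be the closure of its image, an irreducible hypersurface. Put
\[\Lambda=\{(s',\eta,e)\in\mathcal H\times E:s'+e^2\in U\}.\]

\begin{lemma}\label{sweep}
On a connected finite \'etale cover $\tilde\Lambda$ of $\Lambda$ there is a map $x:\tilde\Lambda\to\Theta$ with $2x=\nu$. It has dense image, and $q_\eta$ is nondegenerate at a general point of $\mathcal H$.
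\end{lemma}

\begin{proof}
By Corollary~\ref{indec}, $\Theta$ is irreducible. It has the same dimension as $\Lambda$. By Lemma~\ref{AJ}, $x$ has generically maximal rank exactly when $q_\eta$ is generically nondegenerate.

In case (Y), Corollary~\ref{pencilY} gives $\deg L=-2$, so $x\in\Theta$. The tangent space to the determinantal locus is the quartic part of the ideal of $3\times3$ minors of $M$. This ideal is Gorenstein, with Hilbert function $(1,4,10,4,1)$ \cite{GN}. So determinantal quartics fill an open subset of $\mathcal H$, and $q_\eta$ is the socle pairing, which is nondegenerate.

In case (G), $x$ exists by Corollary~\ref{pencilG}. Suppose first that $d\theta\ne0$ at a general $x$. Then $x$ determines $(s,[e])$. The map $\Lambda\dashrightarrow U\times\PP(E)$ is generically finite, so we are done. Otherwise Lemma~\ref{heat} gives a nonzero quadric in $K_s$ whose kernel contains $q_\eta(E)\cap\ker e$. This condition is closed where $q_\eta(e)\ne0$, so it holds at a general point of $\tilde\cC\times E$. There this subspace has dimension $5$ and contains $I\oplus I'$. This contradicts Lemma~\ref{algG}.
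\end{proof}

Let $\cN\subset\Theta\times\PP(E)$ be the closure of the graph of the fibrewise Gauss map. Let $\gamma:\cN\to U\times\PP(E)$ be the projection, which is generically finite. By Lemma~\ref{AJ}, $(x,[e])$ defines a dominant map from $\{e\ne0\}\subset\tilde\Lambda$ to $\cN$. Its graph is a component of a fibre product over $U\times\PP(E)$, so it is algebraic.

Consequently, every point of $\cN$ over $(s,[e])$ is the limit, as $\tau\to0$ on a smooth algebraic curve, of the images of points
\begin{equation}\label{arc}
\bigl(s'(\tau),\ \eta(\tau),\ r(\tau)e(\tau)\bigr),\qquad s(\tau)=s'(\tau)+r(\tau)^2e(\tau)^2\to s,\quad e(\tau)\to e.
\end{equation}
Here $r$ is a rational function of $\tau$.

\begin{lemma}\label{finite}
For every $s\in U$ and very general $e$, the fibre $\gamma^{-1}(s,[e])$ is finite.
\end{lemma}

\begin{proof}
Near $s$, the hypersurface $\mathcal D$ is a finite union of smooth branches. The squares span $\sS$, so the line $\ell=s+\C e^2$ is not contained in $\mathcal D$. The variety $J_s$ has countably many abelian quotients. By Lemma~\ref{ivhs}(3), we may assume that $d\wp_s(e^2)$ kills the cotangent space of no nonzero quotient. Then $\cJ$ has no fixed part over any finite cover of $\ell$. By the Lang--N\'eron theorem, it has countably many sections over each such cover.

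Let $(x,[e])$ be in the fibre, and choose an arc \eqref{arc}. Consider
\[(\tau,t)\longmapsto\nu\bigl(\eta(\tau),(r(\tau)+t)e(\tau)\bigr).\]
This is a rational section of the pullback of $\cJ$ by the map $s(\tau)+(2r(\tau)t+t^2)e(\tau)^2$. A rational section of an abelian scheme over a smooth variety is regular.

Suppose $r_0=r(0)$ is finite. Then $2x$ is the value at $t=0$ of a section over the cover $t\mapsto s+(2r_0t+t^2)e^2$ of $\ell$. There are finitely many choices of $r_0$, since $s-r_0^2e^2\in\mathcal D$. If $r$ has a pole, replace $t$ by $t/r$ to get a section over $t\mapsto s+2te^2$. So the fibre is countable, and hence finite.
\end{proof}

\begin{lemma}\label{bounded}
Let $p=(x,[e])\in\cN$ lie in a finite fibre of $\gamma$, and suppose that $2x$ is not $2$-torsion. For $u\in\sS$, the ratio $|\partial_u\theta|/\|d\theta\|$ is bounded near $p$. Here $d$ is the differential along the fibres.
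\end{lemma}

\begin{proof}
Locally on $\cN$ we have $d\theta=\kappa e$ for a function $\kappa$. Let $F$ be a component of the divisor $\{\kappa=0\}$ through $p$. We claim that $F$ dominates $U$. The image $\gamma(F)$ is a divisor. So if the claim fails, then $\gamma(F)=B\times\PP(E)$ for a hypersurface $B\subset U$.

Let $\mathcal D^\circ\subset\mathcal D\cap U$ be the dense open set over which all $q_\eta$ are nondegenerate. Call a line $s+\C e^2$ \emph{good} if it misses $\mathcal D\setminus\mathcal D^\circ$ and the equation of $\mathcal D$ has its generic degree on it. A general such line is good. Since the squares span $\sS$, the hypersurface $B$ is not invariant under translation by a general square. So the lines arising from $B\times\PP(E)$ are dense, and a general point of $F$ lies over a good line.

For an arc \eqref{arc} through this point, $r_0$ is then finite and $s'(0)\in\mathcal D^\circ$. If $r_0=0$, then $2x$ is $2$-torsion along $F$, contrary to the assumption at $p$. So $F$ is dominated by a divisor of $\tilde\Lambda$ on which $q_\eta$ is generically nondegenerate. This divisor lies over $B$, so its fibres over $B$ have dimension $9$. By Lemma~\ref{AJ}, their general points are immersed in $\Sing\Theta_s$. This is impossible, as $\Theta_s$ is reduced. The claim follows.

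Pass to the normalization of $\cN$. By the claim, it is submersive over $U$ at a general point of each component of $\{\kappa=0\}$ through a preimage of $p$. Lift $u$ there and differentiate $\theta=0$. This gives $\partial_u\theta+\kappa\,e(\dot x)=0$. So $\partial_u\theta/\kappa$ is regular in codimension one, and hence regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
Let $\Sigma\subset\Theta_s$ be admissible, with leading term $f_m$ at a general point $x$. Suppose that $\lambda=\Delta_uf_m\ne0$ for some $u\in\sS$. Restrict the family to the line $s+\tau u$. Since $m\le3$, the heat equation gives, at $\tau=\epsilon^2$ and at the point $x+\epsilon y$,
\[\theta=\epsilon^m(f_m+\lambda)(y)+O(\epsilon^{m+1}),\qquad\partial_\tau\theta=\epsilon^{m-2}\lambda(y)+O(\epsilon^{m-1}),\qquad d\theta=O(\epsilon^{m-1}).\]
Choose $y$ with $f_m(y)=-\lambda(y)\ne0$. By Euler's formula, it is a smooth point of $\{f_m+\lambda=0\}$. So there is an arc in $\Theta$ tending to $x$ along which $|\partial_\tau\theta|/\|d\theta\|$ is unbounded.

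Let $\cN_u\subset\cN$ be the closure of the graph of the Gauss map over this line. On its normalization, $\partial_\tau\theta/\kappa$ has a polar divisor through a point over $x$. As in Lemma~\ref{bounded}, no polar component dominates the line. So some polar component maps onto a component $F$ of the fibre of $\cN_u$ at $\tau=0$, whose image $\Sigma'$ satisfies $\Sigma\subset\Sigma'\subset\Sing\Theta_s$.

Every component of a specialization of conormal varieties is a conormal variety \cite[Lemma 2.3]{CK}. So $F$ is the conormal variety of $\Sigma'$. If an abelian subvariety stabilizes $\Sigma'$, its tangent vectors are singular for every $f_m$. It is therefore zero, by admissibility. By Weissauer's theorem \cite{We}, the conormal variety of a subvariety with finite stabilizer dominates $\PP(E)$. As $\dim\Sigma'>0$, Lemmas~\ref{finite} and~\ref{bounded} apply at a very general point of $F$. This contradicts the existence of the pole.
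\end{proof}

\section{Isomorphisms of intermediate Jacobians}\label{sec:torelli}
In this section we prove Theorem~\ref{main}. The first two lemmas recover the geometry from the quadrics.

\begin{lemma}\label{recoverY}
In case \textup{(Y)}, suppose that $f\in\mathrm{GL}(E)$ carries $I_{\rm Ver}$ into $K_s$. Then $f$ is induced by an element of $\mathrm{GL}(S_1)$.
\end{lemma}

\begin{proof}
For $K\subset\Sym^2E$, put $\mathrm{Syz}(K)=\ker(\bigwedge^4E\otimes K\to\bigwedge^3E\otimes\Sym^3E)$. The Veronese threefold has Betti numbers $1,20,64,90,64,20,1$, and its resolution is linear except at both ends. So $\mathrm{Syz}(I_{\rm Ver})\ne0$.

We claim that the Koszul differential $d:\bigwedge^4E\otimes\fj(s)_4\to\bigwedge^3E\otimes S_6$ is injective. Write $\fj(s)_4=\C^4\otimes S_1$ using the partials. For $\sigma$ in the kernel, $d\sigma\in\bigwedge^3E\otimes\C^4\otimes S_3$ has coefficients in the span of the six Koszul relations among the partials. These relations have no syzygy with quadratic coefficients. So $d^2\sigma=0$ gives $d\sigma=0$. Finally, $\bigwedge^4E\otimes S_1\to\bigwedge^3E\otimes S_3$ is injective by Green's vanishing theorem \cite[Theorem 3.a.1]{Gr}, as $\dim S_1=4$. This proves the claim.

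Thus $\mathrm{Syz}(K_s)=\mathrm{Syz}(I_{\rm Ver})$, and $f$ preserves this space. Being irreducible, $I_{\rm Ver}$ is the smallest $K$ for which $\bigwedge^4E\otimes K$ contains it. So $f$ preserves the Veronese threefold.
\end{proof}

\begin{lemma}\label{recoverG}
Let $A,A'$ be Lagrangians without decomposable vectors. Let $f:A\to A'$ be a linear isomorphism that identifies their spaces of Pl\"ucker quadrics. Then $f$ is induced, up to a scalar, by a unique $g\in\sG$.
\end{lemma}

\begin{proof}
Let $\mathbf T$ be the bigraded Tor algebra of the coordinate ring of $\Gr(3,6)$ over its polynomial ring. The equations of $A$ form a regular sequence on this ring. So $\mathbf T=\Tor^{\Sym A^*}(\Sym A^*/(p_g),\C)$, and likewise for $A'$. Hence $f$ induces an automorphism of $\mathbf T$. Here $\mathbf T_{1,2}=\fsl_6$, and the Hilbert function gives $\dim\mathbf T_{2,3}=140$.

\emph{Step 1: $\Aut\mathbf T$ acts on $\mathbf T_{1,2}$ through $\C^*\cdot\sG$.} Choose a Levi subalgebra $\mathfrak l$ of $\operatorname{Lie}\Aut\mathbf T$ containing $\fsl_6$. The adjoint module is irreducible, and it is not a tensor product of modules of dimensions $5$ and $7$. So exactly one simple factor $\mathfrak l_1$ of $\mathfrak l$ acts nontrivially on $\mathbf T_{1,2}$. It has rank at least $5$ and an irreducible module of dimension $35$. Thus it is $\fsl_6$, $\fsl_7$, $\mathfrak{so}_{35}$ or $\fsl_{35}$. The module $\bigwedge^3\C^7$ is reducible under $\fsl_6$, which excludes $\fsl_7$.

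In the last two cases, a nontrivial $\mathfrak l_1$-isotypic part of $\mathbf T_{2,3}$ would consist of at most four copies of a $35$-dimensional module. It would then contain the adjoint module of $\fsl_6$. This is impossible, since $-1\in\mathrm{SL}_6$ acts by $-1$ on $\mathbf T_{2,3}$. So $\mathfrak l_1$ fixes each $\sigma\in\mathbf T_{2,3}$, and the annihilator of $\sigma$ in $\mathbf T_{1,2}$ is zero or everything.

But the coordinate ring of $\Gr(2,5)$ is a retract of that of $\Gr(3,6)$, so its Tor algebra embeds in $\mathbf T$. In the Pfaffian resolution, multiplication pairs the five quadrics perfectly with their five syzygies. Any of these syzygies has a proper nonzero annihilator. Hence $\mathfrak l_1=\fsl_6$. Its normalizer in $\mathrm{GL}(\mathbf T_{1,2})$ is $\C^*\cdot\Aut\fsl_6=\C^*\cdot\sG$.

\emph{Step 2.} After composing with an element of $\sG$ and rescaling, we have $\mu(f(a))=\mu(a)$. Here $\mu:\bigwedge^3V_6\to\fsl_6$ is the moment map. Put $\hat a=\mu(a)a$, the symplectic gradient of the invariant quartic. We recall the three orbits of indecomposable vectors; see \cite{Hi}.
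\begin{itemize}
\item Off the quartic, $a=\alpha+\alpha'$, where the decomposable vectors $\alpha,\alpha'$ correspond to the eigenspaces of $\mu(a)$. Moreover $\langle a,\hat a\rangle=\langle\alpha,\alpha'\rangle$.
\item At smooth points of the quartic, $\hat a$ is nonzero and decomposable.
\item The remaining vectors lie in some $F_v$.
\end{itemize}
Vectors of the third kind form a cone of dimension $5$ in $A$. The space $A$ is not contained in the quartic, for otherwise $\hat a\in A^\perp=A$ would be decomposable. So $f(a)\in\langle a,\hat a\rangle$ for general $a$. That is, $f(a)\wedge a=h(a)\,\hat a\wedge a$ for a rational function $h$ of degree $-2$. The zeros of $\hat a\wedge a$ have codimension at least $2$, so $h$ is a polynomial, and hence zero. Thus $f$ is a scalar.

Finally, if $g$ is scalar on $A$, then it is scalar on $\fsl_6$, so $g=1$.
\end{proof}

\begin{lemma}\label{scalar}
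An automorphism of $J_s$ acting on $E$ by a scalar is $\pm1$.
\end{lemma}

\begin{proof}
Otherwise $H_1(J_s,\Z)$ is a positive unimodular Hermitian lattice of rank $10$ over $\Z[i]$ or $\Z[e^{2\pi i/3}]$. Call its form $h$. In the first case, $\operatorname{Re}h$ is unimodular of rank $20$, so its minimum is at most $2$ \cite{RS}. In the second case, $2\operatorname{Re}h$ is even and $3$-modular of rank $20$, so its minimum is at most $4$ \cite{Qu}. In either case some vector has $h(v,v)\in\{1,2\}$. The reflection in $v$ is an automorphism of $J_s$, with eigenvalues $(-1,1,\dots,1)$ on $E$. It preserves $\sK(J_s)$.

In case (Y), Lemma~\ref{recoverY} makes this reflection a symmetric square, which it is not. In case (G), Lemma~\ref{recoverG} shows that it acts on $K_s=\fsl_6$ as a multiple of some $g\ne1$. An automorphism of $\fsl_6$ has a nonzero fixed vector, so the multiple is $\pm1$. Thus $g$ is an involution with an eigenspace of dimension at most $9$. But the eigenspaces of the involutions of $\fsl_6$ have dimensions $(25,10)$, $(19,16)$, $(17,18)$, $(15,20)$ and $(21,14)$.
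\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For a quartic $s$ and $j\ne i$, we have $x_j\partial_js-s\in\fsl_4\cdot s$ and $x_i(x_j\partial_js)=x_j(x_i\partial_js)$. Hence
\begin{equation}\label{socle}
S_1\cdot s\subset S_1\cdot(\fsl_4\cdot s)=\fj(s)_5 .
\end{equation}

(1) By Theorem~\ref{cones}, an isomorphism would carry $K_s^\circ$ into the Pl\"ucker quadrics. Both spaces have dimension $35$, so they would coincide. By \eqref{socle}, $s$ is a nonzero socle element of degree $2$ in $\Sym E/(K_s^\circ)$. This contradicts Lemma~\ref{ivhs}(3).

(2) An automorphism of $X_s$ acting trivially on $E$ acts trivially on $\PP^3$, and the covering involution acts by $-1$. This gives injectivity.

Let $f:J_s\to J_{s'}$ be an isomorphism. By Theorem~\ref{cones} and Lemma~\ref{recoverY}, we may change coordinates so that $f$ is a scalar on $E$. Then $\fsl_4\cdot s'\subset\fj(s)_4$. By \eqref{socle} and Macaulay duality, $\fj(s')_3\subset\fj(s)_3$. Lemma~\ref{ST} gives $S_1=L_1\oplus\dots\oplus L_r$ with $s=\sum s_i$ and $s'=\sum\lambda_is_i$. Rescaling the $L_i$ gives an isomorphism $X_s\cong X_{s'}$.

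So we may assume that $s'=s$ and that $f$ acts on $L_iL_j\subset E$ by $\zeta_i\zeta_j$. It suffices to show that all $\zeta_i/\zeta_r$ lie in $\mu_4$. Then $f$ differs from an automorphism of $X_s$ by a scalar, and Lemma~\ref{scalar} applies.

Assume $r\ge2$, and order the $d_i=\dim L_i$ increasingly. The group $\mu_4^r$ acts on $X_s$ and commutes with $f$. It acts on $L_iL_j$ by the character $\chi_{ij}=a_ia_j\prod a_l^{d_l}$, and these characters are distinct. Its isotypic parts in $H^1(J_s,\C)=E\oplus\bar E$ are defined over $\Q(i)$; here the bar is complex conjugation. Since $f$ has finite order, we get two rules.
\begin{itemize}
\item $\zeta_i\zeta_j\in\mu_4$, unless $\bar\chi_{ij}$ occurs in $E$ with the same multiplicity as $\chi_{ij}$.
\item If $\chi_{ij}$ is real, then $\zeta_i\zeta_j\in\mu_4\cup\mu_6$.
\end{itemize}
For $(d_i)=(1,1,1,1)$ or $(1,1,2)$, no $\bar\chi_{ir}$ occurs in $E$, and we are done.

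For $(1,3)$, the characters $\chi_{11},\chi_{22}$ are conjugate, with multiplicities $1$ and $6$. So $\zeta_1^2,\zeta_2^2\in\mu_4$. As $\chi_{12}$ is real, the eighth root of unity $\zeta_1\zeta_2$ also lies in $\mu_4$.

For $(2,2)$, we get $\zeta_1\zeta_2\in\mu_4$ and $\zeta_1^2,\zeta_2^2\in\mu_4\cup\mu_6$. If $f^4\ne1$, then $f^4$ has order $3$ and its fixed space in $E$ is $L_1L_2$. The projector onto the fixed part of $H^1(J_s,\Q)$ then lies in both $\Z[\frac13][f]$ and $\Z[\frac12][\mu_4^r]$. So it is integral, contradicting Corollary~\ref{indec}. Thus $f^4=1$, as needed.

(3) Theorem~\ref{cones} and Lemma~\ref{recoverG} attach to each isomorphism $J_s\to J_{s'}$ an element $g$ with $gA(s)=A(s')$. This is compatible with composition. By Lemma~\ref{scalar}, it is injective modulo $\pm1$.

Conversely, such a $g$ defines a local biholomorphism $t\mapsto t'$ of $U$ with $J_t\cong J_{t'}$ for all $t$. By Baire's theorem, one isomorphism of the lattices gives a holomorphic family of isomorphisms $f_t:J_t\to J_{t'}$. A general Lagrangian has trivial stabilizer in $\mathrm{PGL}_6$ \cite[Proposition B.9]{DK1} and is not self-dual \cite{OG}. So $df_t$ is proportional to $g$ for general $t$. By continuity this also holds at $s$.
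\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Statement (4) implies (1) and (3) by \cite{KP,DK1}; see \cite[Theorem 1.9]{BP}. Statement (1) implies (2) by \cite[Lemma 5.30]{Pe}. Statement (3) implies (2) by \cite{CG} and Corollary~\ref{indec}. Finally, (2) implies (4) by Theorem~\ref{main}.
\end{proof}

\section{Kuznetsov components over an arbitrary field}\label{sec:p}
In this section we prove Theorem~\ref{anyfield}. Fourier--Mukai equivalences survive extension of scalars. So the case of characteristic zero follows from the case of $\C$. We now work over an algebraically closed field $\Bbbk$ of characteristic $p>0$.

For $V=Y$ or $X$, let $\pi:V\to\mathbb G$ be the map to $\PP^3$ or $\Gr(2,5)$. Let $\mathcal Q$ be the tautological quotient bundle.

\begin{lemma}\label{coh}
The pair $(\cE,\cO_V)$ is exceptional, $H^\bullet(V,\cE^*)=H^0(\mathbb G,\cE^*)$, and $H^2(T_V)=0$. Moreover:
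\begin{enumerate}
\item $h^1(T_X)\ge22$, every deformation of $X$ is a GM threefold, and $h^0(\pi^*\Omega_{\mathbb G}(1))=2$ if $X$ is ordinary;
\item $\pi:Y\to\PP^3$ is separable, $h^0(\Omega_{Y/\PP^3}(2))=1$, $h^0(T_Y)=0$ and $h^1(T_Y)=19$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Gr(2,5)$, the bundles $\cE^*(-i)$ and $\Sym^2\cE^*(-i)$ are acyclic for $1\le i\le5$, and $\cO(-i)$ is acyclic for $1\le i\le4$. To see this in every characteristic, write them as direct images of line bundles on the flag variety $\mathrm{Fl}(1,2;5)$ and push forward to $\PP^4$. The Koszul resolution of $\pi_*\cO_X$ consists of $\cO$ and terms $\cO(-i)$ with $1\le i\le4$. This gives the assertions about $\cE$.

The sequence $0\to\cE^*\otimes\cE\to V_5\otimes\cE^*\to T_{\mathbb G}\to0$ shows that $\pi^*T_{\mathbb G}$ has no higher cohomology. The normal sequence of $X$ in the cone then gives $H^2(T_X)=H^3(T_X)=0$, and shows that all deformations are embedded. Also $\chi(T_X)=-22$, as in characteristic zero. The dual sequence shows that $\Omega_{\mathbb G}(j)$ is acyclic for $j=1,-1,-2,-3$, and that $H^\bullet(\Omega_{\mathbb G})=\Bbbk[-1]$. For ordinary $X$, the two linear equations thus give $h^0(\pi^*\Omega_{\mathbb G}(1))=2$.

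Let $Y=\{f=0\}$, with partials $f_w,f_0,\dots,f_3$. If $f_w=0$, then $p=2$ and $Y=\{w^2=F\}$. This is singular over the zeros of $dF$, which exist since $c_3(\Omega_{\PP^3}(4))\ne0$. So $\pi$ is separable, and $\Omega_{Y/\PP^3}(2)$ is the structure sheaf of the divisor $\{f_w=0\}$, which has $h^0=1$. Each point of this divisor is singular on exactly one plane section, so we may assume that the section $x_0=0$ is smooth. By Euler's relation, $f,f_w,f_1,f_2,f_3$ is then a regular sequence.

A vector field on $Y$ gives a relation $\sum l_if_i+qf_w+cf=0$ of degree $4$. Eliminating $f_0$ with Euler's relation gives a syzygy of degree $5$ of the regular sequence. Hence $x_0l_i-l_0x_i\in\Bbbk f_w$ for $i=1,2,3$. Reducing modulo $x_0$ gives $l_0\in\Bbbk x_0$. After subtracting a multiple of Euler's relation, we have a syzygy of degree $4$ of the regular sequence, which must be zero. So $h^0(T_Y)=0$. The other assertions follow from the Euler and normal sequences.
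\end{proof}

The projection onto $\Ku(V)$ has a kernel $\cP_V$ on $V\times V$, given by a triangle
\[\cR_V\to\cO_\Delta\to\cP_V,\qquad\cR_V=[\mathcal Q^*\boxtimes\cE\to\cO].\]
For $\kappa\in H^1(T_V)$, let $o(\kappa)\in\Ext^2(\cP_V,\cP_V)$ be the obstruction to deforming $\cP_V$ when one chosen factor is deformed by $\kappa$.

\begin{lemma}\label{HH}
We have $\Ext^i(\cP_Y,\cP_Y)=0$ for $i<0$ and $i=1$, and $\dim\Ext^2(\cP_Y,\cP_Y)\le20$. The map $o$ is injective for $Y$. For ordinary $X$, its kernel has dimension at most $2$.
\end{lemma}

\begin{proof}
By semiorthogonality, $\Ext^\bullet(\cP_V,\cP_V)=H^\bullet(\Delta^!\cP_V)$. The complex $\Delta^!\cO_\Delta$ has cohomology sheaves $\bigwedge^iT_V$. The complex $\Delta^!\cR_V$ has cohomology $\pi^*\Omega_{\mathbb G}(-K_V)$ in degree $2$ and $\cO(-K_V)$ in degree $3$. Compare $\cR_V$ with a local Koszul resolution of $\cO_\Delta$. The induced map is an isomorphism in degree $3$. In degree $2$ it is
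\[d\pi:\pi^*\Omega_{\mathbb G}(-K_V)\to\Omega_V(-K_V)=\textstyle\bigwedge^2T_V.\]
For $Y$ this is injective. So $\Delta^!\cP_Y$ has cohomology $\cO_Y$, $T_Y$ and $\Omega_{Y/\PP^3}(2)$ in degrees $0,1,2$. Lemma~\ref{coh} gives the first assertion.

Let $\tilde\kappa\in\Ext^2(\cO_\Delta,\cO_\Delta)$ be the obstruction for $\cO_\Delta$. The map $\kappa\mapsto\tilde\kappa$ is injective, since a deformation of $\cO_\Delta$ trivializes the deformation of $V$. Obstruction classes are functorial \cite{HT}. So $o(\kappa)=0$ implies that $\tilde\kappa$ comes from
\[\Ext^2(\cO_\Delta,\cR_V)=H^0(\pi^*\Omega_{\mathbb G}(-K_V)).\]
For ordinary $X$ this space has dimension $2$. For $Y$ it injects into $H^0(\bigwedge^2T_Y)$. The image of $\tilde\kappa$ there is zero, because $\kappa$ is locally trivial. So $\kappa=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{anyfield}]
Suppose that $\Ku(Y)\simeq\Ku(X)$. Let $\mathcal F$ be the kernel on $Y\times X$ of the projection followed by the equivalence. Then $\Ext^\bullet(\mathcal F,\mathcal F)=\Ext^\bullet(\cP_Y,\cP_Y)$.

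By Lemma~\ref{coh}, the miniversal deformation rings $R_X$ and $R_Y$ are power series rings over the Witt ring of $\Bbbk$, in $n\ge22$ and $19$ variables. By Lemma~\ref{HH} and \cite{Li}, the locus over which $\mathcal F$ deforms is given by a quotient $R$ of $R_X\hat\otimes R_Y$ by at most $20$ equations. So
\[\dim R\ge(1+n+19)-20=n.\]
The deformation of $\mathcal F$ is algebraizable \cite{Li}. It gives an equivalence of Kuznetsov components at every point of $\operatorname{Spec}R$, since this is an open condition. By the case of characteristic zero, $p$ is nilpotent in $R$.

Tangent vectors to $R/p$ are pairs $(\kappa_X,\kappa_Y)$. If one entry vanishes, composing with the inverse kernel shows that $o$ kills the other. By Lemma~\ref{HH}, $\kappa_X$ therefore determines $\kappa_Y$, so $R_X\to R$ is onto. Since $\dim R\ge n$ and $p$ is nilpotent, it follows that $R/p=R_X/p$.

Thus the equivalence extends along every deformation of $X$ in characteristic $p$. After enlarging $\Bbbk$, we may assume from the start that $X$ is ordinary. Then the map $(\kappa_X,\kappa_Y)\mapsto\kappa_Y$ has kernel of dimension at most $2$, by Lemma~\ref{HH}. So $n\le19+2$, which contradicts $n\ge22$.
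\end{proof}

\end{document}
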